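\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bE{{\mathbb E}}
\def\bF{{\mathbb F}}
\def\bM{{\mathbb M}}
\def\bQ{{\mathbb Q}}
\def\calB{{\mathcal B}}
\def\calC{{\mathcal C}}
\def\calD{{\mathcal D}}
\def\calH{{\mathcal H}}
\def\calK{{\mathcal K}}
\def\calS{{\mathcal S}}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Survival and angles in multi-type FPP]{Surviving species conquer cones of positive angle in multi-type FPP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider competing infections in first-passage percolation (FPP) on the Poisson--Delaunay triangulation, with an arbitrary continuous passage time distribution. We prove that each species either stays bounded or conquers a finite union of cones of positive angle. For three neighbouring seeds, averaging over the starting times, we find an exact and distribution-free formula for the directions of the competition interface. We also show that no direction carries more than two Busemann functions.
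\end{abstract}

\maketitle

\section{Introduction}

In first-passage percolation \cite{HW65} the edges of a graph carry independent non-negative passage times, and an infection started at a vertex reaches every other vertex along the fastest path. When the passage times have a continuous law these paths are unique, and they form the \emph{tree of infection}.

H\"aggstr\"om and Pemantle \cite{HP98} studied the ends of this tree by starting several species from different seeds and giving each vertex to the first species that arrives. A species \emph{survives} if it collects infinitely many vertices. On the square lattice two species can survive together \cite{HP98,GM05,H05}, and Ahlberg \cite{A20} showed that $k$ species can do so precisely when the tree of infection has at least $k$ ends. These results do not prevent a species from surviving inside a corridor of density zero.

Pimentel \cite{P07} considered the same competition on the Delaunay triangulation of a Poisson process, where the limit shape is a disc. Assuming an exponential moment, he proved that every branch of the interface between the species has an asymptotic direction, so that the territories are asymptotically cones. He also proved that species placed on a large regular polygon obtain nearly equal angles. His theorem allows two branches to have the same direction, and hence allows a cone of angle zero.

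To exclude this one has to solve a form of the \emph{no three geodesics} problem. That problem was solved by Coupier \cite{C11} for exponential last-passage percolation, by Busani \cite{B25} for the directed landscape, and very recently by Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} for directed last-passage percolation with general weights, under moment conditions. We know of no solution for an undirected model. In this paper we assume only that the passage time distribution is continuous, and our main results are the following:
\begin{itemize}
\item Every surviving species conquers a positive angle (Theorem \ref{t1}). The same holds on the square lattice if the limit shape is strictly convex and differentiable (Theorem \ref{t6}).
\item For three seeds on a face, with starting times averaged out, two of the three interface directions fall in a given arc of length $\phi$ with probability $(\phi-\sin\phi)/2\pi$. The smallest angle is at most $\eps$ with probability of order $\eps^2$ (Theorem \ref{t2}).
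\item In all directions simultaneously there are at most two Busemann functions (Theorem \ref{t5}).
\end{itemize}

The main idea is to let three Busemann functions compete for the vertices, and to measure the set of additive constants for which their three territories meet at a given face. On one hand this area measures the starting times for which three seeds on the face coexist. On the other hand its spatial average is determined by the linear growth of the Busemann functions. The area is an undirected counterpart of the discrete Jacobian with which \cite{JRS} detects a third geodesic, and similar computations with cyclically ordered distance functions appear in Finsler geometry \cite{I09}. The area does not see three territories that run side by side without meeting at a face. This case matters when there are several seeds, and we treat it by a modification argument in the spirit of Licea and Newman \cite{LN96}.

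\subsection{The competition model}
Let $\calD=(\calD_v,\calD_e)$ be the Delaunay triangulation of a Poisson process of intensity one in $\bR^2$, and let $v(x)$ be the vertex nearest to $x$. The edges carry i.i.d.\ passage times $\tau_e$ whose law $\bF$ on $[0,\infty)$ has no atoms. \emph{No moment condition is imposed.} We write $T(v,w)$ for the first-passage time between two vertices and $\rho(v,w)$ for the almost surely unique geodesic. Functions of vertices are extended to the plane through $x\mapsto v(x)$. There is a time constant $\mu\in(0,\infty)$ such that $T(0,x)/|x|\to\mu$ in probability (Lemma \ref{lreg}).

A path or sequence going to infinity has \emph{direction} $\theta\in\bR/2\pi\bZ$ if $z/|z|\to e^{i\theta}$ along it. The \emph{limit directions} of a set are the directions of the sequences contained in it. We write $D(R)$ for the closed disc of radius $R$ about the origin.

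Take distinct vertices $x_1,\dots,x_k$, the seeds, and real starting times $t_1,\dots,t_k$. The model of \cite{P07} is the case $t_1=\dots=t_k=0$. The arrival time at $v$ is
\[
d(v):=\min_j\{t_j+T(x_j,v)\},
\]
and the territory $\calB_j$ consists of the vertices at which $j$ is the smallest index attaining this minimum. If $v\in\calB_j$ then $\rho(x_j,v)\subseteq\calB_j$, and these geodesics form the \emph{forest of infection}. Let $B_j(t)$ be the union of the Voronoi tiles of the vertices $v\in\calB_j$ with $d(v)\leq t$. A \emph{branch of the competition interface} is an infinite self-avoiding path of Voronoi edges, each of which separates tiles of different species.

Let $\Theta_j$ be the closed set of limit directions of $\calB_j$. It is non-empty exactly when species $j$ survives. Let $\Theta$ be the set of directions that belong to more than one $\Theta_j$.

\begin{theorem}\label{t1}
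Fix $k\geq2$ and $t_1,\dots,t_k$. Almost surely the following hold for every choice of seeds.
\begin{enumerate}
\item[(a)] The set $\Theta$ is finite. Each $\theta\in\Theta$ separates an arc of one species from an arc of another, and belongs to no third $\Theta_j$. Every branch of the competition interface has a direction in $\Theta$.
\item[(b)] If species $j$ survives, then $\Theta_j$ is a finite union of closed arcs of positive length, and $B_j(\infty)$ has asymptotic density $|\Theta_j|/2\pi>0$. Moreover, in the Hausdorff distance,
\[
\lim_{t\to\infty}t^{-1}B_j(t)=\{re^{i\theta}:\theta\in\Theta_j,\ 0\leq r\leq1/\mu\}.
\]
\end{enumerate}
\end{theorem}

The next theorem says how small the angles can be. Put seeds at the three vertices of a face $f$, with starting times $(0,t_2,t_3)$, and let $c(f)$ be the centroid of $f$. Define the measure
\[
\bM(\,\cdot\,):=\frac12\,\bE\sum_{f:\,c(f)\in[0,1)^2}\int_{\bR^2}\mathbf 1\{\text{all three species survive, and }\cdot\,\}\,dt_2\,dt_3 .
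\]
Since there are two faces per unit area on average, $\bM$ describes a typical face. The order of its vertices plays no role.

\begin{theorem}\label{t2}
The total mass of $\bM$ is $\pi\mu^2$. Under the probability measure $\bQ:=\bM/\pi\mu^2$ the set $\Theta$ has exactly three points, and for every open arc $I$ of length $\phi\leq2\pi$,
\begin{equation}\label{elaw}
\bQ\big(I\text{ contains at least two points of }\Theta\big)=\frac{\phi-\sin\phi}{2\pi}.
\end{equation}
Consequently, for $0<\eps\leq1$,
\begin{equation}\label{esmall}
\tfrac1{20}\eps^2\leq\bQ\big(\min_j|\Theta_j|\leq\eps\big)\leq\tfrac43\eps^2 .
\end{equation}
\end{theorem}

We also extend the polygon theorem of \cite{P07} to arbitrary configurations. For distinct points $y_1,\dots,y_k\in\bR^2$, let $N_j$ be the set of $\theta$ for which $\la y_l,e^{i\theta}\ra$ is maximal at $l=j$.

\begin{theorem}\label{t3}
Start $k\geq 2$ species at time zero from $v(ry_1),\dots,v(ry_k)$, and let $\eps>0$. With probability tending to one as $r\to\infty$, each $\Theta_j$ lies in the $\eps$-neighbourhood of $N_j$.
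\end{theorem}

Thus a species at a corner of the convex hull survives, with high probability, and its angle converges to the exterior angle at that corner. A species in the interior of the hull stays bounded with high probability.

\subsection{Busemann functions in all directions}
We call a semi-infinite geodesic a \emph{ray}. Let $\calH_\theta$ be the set of pointwise limits of $T(\cdot,z_n)-T(0,z_n)$ along sequences $(z_n)$ with direction $\theta$. When $(z_n)$ is a ray $g$ the limit always exists. It is denoted by $h_g$ and called the Busemann function of $g$.

\begin{theorem}\label{t4}
\begin{enumerate}
\item[(a)] Almost surely every ray has a direction, and if $(z_n)$ has direction $\theta$ then so does every subsequential limit of $\rho(v,z_n)$, for every vertex $v$.
\item[(b)] Almost surely, as $|x|\to\infty$, uniformly in $\theta$ and $h\in\calH_\theta$,
\[
h(x)=-\mu\la x,e^{i\theta}\ra+\big(T(0,x)-\mu|x|\big)+o(|x|).
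\]
\item[(c)] For each fixed $\theta$, almost surely $\calH_\theta$ consists of a single function $H^\theta$.
\end{enumerate}
\end{theorem}

In particular $H^\theta((n,0))/n\to-\mu\cos\theta$ in probability. The convergence is almost sure whenever that of $T(0,(n,0))/n$ is, for instance if $\bF$ has finite mean \cite{VW90}. This is the limit conjectured by Howard and Newman \cite{HN01}, for which \cite{P07} gave bounds that match at $\theta=0$. On the lattice, under moment conditions, linear growth of Busemann functions is due to Damron and Hanson \cite{DH14} and to Ahlberg and Hoffman \cite{AH}. For us Theorem \ref{t4} is mainly a tool. The key to Theorem \ref{t1} is the following result on the exceptional directions.

\begin{theorem}\label{t5}
\begin{enumerate}
\item[(a)] Almost surely, for every $\theta$, the rays with direction $\theta$, from all starting vertices, have at most two distinct Busemann functions $H^{\theta-}$ and $H^{\theta+}$. Every element of $\calH_\theta$ equals $\min\{H^{\theta-}+c_-,H^{\theta+}+c_+\}$ for some $c_\pm\in(-\infty,\infty]$.
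\item[(b)] Fix $k\geq1$ and $t_1,\dots,t_k$. Almost surely, for every choice of seeds, no three rays of the forest of infection issuing from the seeds have the same direction.
\end{enumerate}
\end{theorem}

The case $k=1$ of (b) is the no three geodesics property. In the directed model, \cite{JRS} proves that property and shows that every ray follows one of two extreme Busemann functions. As noted in Remark 4.8 there, this does not determine the Busemann function of the ray itself, as (a) does.

\begin{theorem}\label{t6}
Consider FPP on $\bZ^2$ with i.i.d.\ continuous passage times having a finite third moment. Assume that the limit shape is strictly convex and has a differentiable boundary. Then Theorems \ref{t1} and \ref{t5} hold, with the disc of radius $1/\mu$ replaced by the limit shape.
\end{theorem}

The preprint \cite{O26} establishes both assumptions on the shape for exponential passage times. Granted that result, every surviving type in the planar Richardson model with equal rates occupies a positive fraction of the lattice.

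\begin{remark}
Theorem \ref{t5} counts Busemann functions and not coalescence classes. We do not prove that, in all directions at once, rays with the same Busemann function coalesce. This is closely related to the jump condition, which \cite{JRS} lists as open outside the solvable models. Nor do we obtain the rate \eqref{esmall} for fixed starting times.
\end{remark}

\subsection*{Overview}
Section \ref{multi} derives Theorems \ref{t1} and \ref{t3} from Theorems \ref{t4} and \ref{t5}. Section \ref{pre} contains a modification lemma, a shape theorem without moments, and the planar topology that we need. In Section \ref{geo} we prove Theorem \ref{t4}, then the area estimate, and from it Theorems \ref{t5}, \ref{t2} and \ref{t6}.

\section{Proof of the shape theorems}\label{multi}

The first lemma uses only Theorem \ref{t4}(a) and the planar fact (P1) of Section \ref{pre-top}.

\begin{lemma}\label{larcs}
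Almost surely, for all seeds and all starting times, each $\theta\in\Theta_j$ is the direction of a ray from $x_j$ contained in $\calB_j$. The set $\Theta$ is finite, and each component of its complement lies in one $\Theta_j$ and misses the others.
\end{lemma}

\begin{proof}
If $z_n\in\calB_j$ has direction $\theta$, any subsequential limit of $\rho(x_j,z_n)$ is the required ray. Suppose that $\Theta_j\cap\Theta_l$ contains three directions, with $j\neq l$, and take a ray of each species in each of them. Going around these six rays in cyclic order, the species changes at least three times, and hence at least four times. Since $\calB_j$ and $\calB_l$ are connected and disjoint, this contradicts (P1). So $\Theta$ is finite. The last claim holds because the sets $\Theta_j$ are closed, cover the circle, and are disjoint off $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\theta\in\Theta$. We first show that the arcs on its two sides belong to different species. Suppose that both belong to $j$. Some $l\neq j$ has a ray $g\subseteq\calB_l$ with direction $\theta$. Let $\Lambda$ be a bi-infinite self-avoiding path, one end of which is a tail of $g$ while the other has direction $\theta+\pi$. We can choose sequences $z_n^\pm\in\calB_j$ with direction $\theta$, one on each side of $\Lambda$. Along a subsequence, $\rho(x_j,z_n^\pm)$ converges to a ray $g_\pm\subseteq\calB_j$ with direction $\theta$.

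These geodesics avoid $g$. They meet the rest of $\Lambda$ only in a fixed finite set, since otherwise Theorem \ref{t4}(a) would give $g_-$ or $g_+$ the direction $\theta+\pi$ as well. After a bounded number of steps each of them therefore stays on its own side of $\Lambda$. Hence $g_-,g,g_+$ are three distinct rays of the forest with direction $\theta$, contrary to Theorem \ref{t5}(b).

So the two arcs belong to different species, each of which has a ray with direction $\theta$. By Theorem \ref{t5}(b) no third species has one. It follows that each $\Theta_j$ is the closure of the union of its arcs. The limit directions of a branch of the interface form a connected subset of the finite set $\Theta$, so there is only one.

Finally, all far vertices whose argument lies in a compact subset of $\Theta_j\setminus\Theta$ belong to $\calB_j$, while the far vertices of $\calB_j$ have arguments close to $\Theta_j$. Together with Lemma \ref{lreg}(ii) and (iii), this gives the density and the limit shape.
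\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The seeds are distinct with probability tending to one. If $\theta\in\Theta_j$, Lemma \ref{larcs} gives a ray $g$ with direction $\theta$ such that $h_g(ry_j)\leq h_g(ry_l)$ for all $l$. By Theorem \ref{t4}(b), $\la y_j-y_l,e^{i\theta}\ra\geq-\delta_r$ for all $l$, where $\delta_r$ does not depend on $\theta$ and tends to zero in probability. The claim follows by compactness.
\end{proof}

\section{Auxiliary results}\label{pre}

\subsection{The probability space}
A configuration $\omega$ consists of the Poisson process together with an independent variable of law $\bF$ for \emph{every} pair of its points. Only the pairs that are edges are used by paths. The law of $\omega$ is invariant under Euclidean motions and mixing under translations.

\begin{lemma}\label{lmod}
Let $\Omega'$ have probability one. For almost every $\omega$ and every finite set $E$ of edges, replacing $(\tau_e)_{e\in E}$ by $\bF^{E}$-almost any vector gives a configuration in $\Omega'$.
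\end{lemma}

\begin{proof}
Condition on the Poisson process. There are countably many sets $E$, and Fubini's theorem applies to each.
\end{proof}

\subsection{A shape theorem without moments}
We use two ergodic theorems on $\bZ^2$.
\begin{enumerate}
\item[(E1)] If $\varrho$ is a stationary ergodic random pseudometric with $\bE\varrho(0,a)^3<\infty$ for all $a$, then almost surely $\varrho(0,a)=m(a)+o(|a|)$ for a deterministic seminorm $m$ \cite{B10}.
\item[(E2)] If $\varphi$ is a random function with $\varphi(0)=0$, stationary increments and $\bE|\varphi(a)|^3<\infty$ for all $a$, then almost surely $\varphi(a)=\ell(a)+o(|a|)$, where $\ell$ is a random linear function with $\bE\ell(a)=\bE\varphi(a)$. This is \cite{BD91}, applied to each ergodic component.
\end{enumerate}
As in Cox and Durrett \cite{CD81}, we compensate for the lack of moments by working with well-connected vertices.

\begin{lemma}\label{lreg}
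Let $\bF$ be any law on $(0,\infty)$. There are constants $L,M,\mu\in(0,\infty)$, a random set of \emph{regular} vertices, and random vertices $\hat a$ for $a\in L\bZ^2$, all covariant under the translations of $L\bZ^2$, such that $\bE T(\hat0,\hat a)^3<\infty$ and the following hold almost surely.
\begin{enumerate}
\item[(i)] $|\hat a-a|=o(|a|)$. For each regular $w$ there is an $a$ with $|w-a|\leq2L$ and $T(w,\hat a)\leq M^2$.
\item[(ii)] About each vertex $v$ there is a disc of radius $o(|v|)$ which contains the tile of $v$ and the edges at $v$. Every path from $v$ that leaves this disc has a regular vertex inside it.
\item[(iii)] $T(0,\hat a)=\mu|a|+o(|a|)$, and $T(0,w)=\mu|w|+o(|w|)$ for regular $w$. For all vertices $v$, $T(0,v)\geq\mu|v|-o(|v|)$.
\end{enumerate}
Moreover $T(0,x)/|x|\to\mu$ in probability.
\end{lemma}

\begin{proof}
Divide the square $a+[-3L/2,3L/2]^2$ into squares of side $L/100$. Call the site $a\in L\bZ^2$ \emph{good} if each small square contains a Poisson point, the large square contains at most $M$ points, and all pairs of these points carry variables in $[1/M,M]$.

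Let $a$ be good and put $Q_a:=a+[-L,L]^2$. A closed disc that meets $Q_a$ and has no Poisson point in its interior has radius less than $L/50$. So the edges and tiles that meet $Q_a$ have diameter less than $L/25$. By following the tiles along a segment we get
\begin{equation}\label{ebox}
T(x,y)\leq M^2\qquad\text{for }x,y\in Q_a .
\end{equation}

Choosing $L$ and then $M$ large makes the probability $q$ of being bad as small as we like. Any $n$ given sites are all bad with probability at most $q^{n/9}$. Let $\calC$ be the union of the infinite nearest-neighbour clusters of good sites. The Peierls argument (see \cite{G99}) shows that each of the following fails with probability at most $Ce^{-cn}$:
\begin{itemize}
\item some circuit of sites of $\calC$ lies in $[-2nL,2nL]^2$ and surrounds $[-nL,nL]^2$;
\item in every $*$-connected set of at least $n$ sites that meets $[-nL,nL]^2$, at least half of the sites are good.
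\end{itemize}
Call $w$ regular if $w\in Q_a$ for some $a\in\calC$. Let $\hat a:=v(a')$, where $a'$ is the site of $\calC$ nearest to $a$, with lexicographic tie-breaking. By Borel--Cantelli, every site $a$ is surrounded by a circuit in $\calC$ within distance $O(\log(2+|a|))$. This and \eqref{ebox} give (i) and (ii).

Suppose that the circuits above exist at scales $n$ and $4n$, and let $a$ be a neighbour of $0$. Then $0'$ and $a'$ are both joined to the larger circuit by good sites inside it, so $T(\hat0,\hat a)\leq CM^2n^2$. Hence $T(\hat0,\hat a)$ has all moments, for every $a$, and (E1) gives $T(\hat0,\hat a)=m(a)+o(|a|)$.

The variables $T(x,\hat a)$, with $a$ the site nearest to $x$, are tight. Therefore $T(0,re^{i\theta})/r\to m(e^{i\theta})$ in probability, and isotropy forces $m=\mu|\cdot|$. Whenever a path meets a box $a+[-L/2,L/2]^2$ with $a$ good, it does so along an edge of passage time at least $1/M$ that meets at most four such boxes. The second Peierls bound thus gives $\mu>0$. The statement about regular vertices follows from (i), and the lower bound for all vertices follows from (ii).
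\end{proof}

In particular geodesics exist, and they are unique when $\bF$ is continuous. Applying the lemma with all passage times equal to one, we get a constant $\nu\in(0,\infty)$ for the graph distance, with $\operatorname{dist}(v(0),v)\geq\nu|v|-o(|v|)$. We fix $\lambda$ such that
\begin{equation}\label{elambda}
\lambda\nu>\mu\qquad\text{and}\qquad\bF\big((\lambda,\infty)\big)>0 .
\end{equation}
This is clearly possible if $\bF$ has unbounded support. Otherwise the law of large numbers along a path with the fewest edges gives $\mu\leq\nu\,\bE\tau_e$, and any $\lambda$ strictly between $\bE\tau_e$ and the top of the support will do.

\subsection{Planar topology}\label{pre-top}
We use the following consequences of the Jordan curve theorem.
\begin{enumerate}
\item[(P1)] Finitely many infinite self-avoiding paths with disjoint tails have a cyclic order. If they have directions, these turn monotonically once around the circle along that order. For four paths in cyclic order, a connected subgraph containing tails of the first and third shares a vertex with every connected subgraph containing tails of the second and fourth.
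\end{enumerate}
Given three such paths with direction $\theta$, we say that $g_0$ lies \emph{between} $g_-$ and $g_+$ if $g_-,g_0,g_+,g_*$ are in cyclic order, in one of the two orientations, for a path $g_*$ with direction $\theta+\pi$.
\begin{enumerate}
\item[(P2)] A bi-infinite self-avoiding path whose ends have directions $\alpha$ and $\beta$ cuts the plane into two components. If $\alpha\neq\beta$, their sets of limit directions are the two closed arcs with endpoints $\alpha$ and $\beta$. If $\alpha=\beta$, one component has $\alpha$ as its only limit direction, and the paths that end in this component are those lying between the two ends.
\end{enumerate}
Two rays that meet infinitely often coalesce, by uniqueness of geodesics. So (P1) applies to pairwise non-coalescing rays.

\begin{lemma}\label{lcol}
Colour the vertices with three colours, so that each class is empty, or connected and infinite. Then at most one face has three colours. If every two classes are joined by an edge, there is such a face.
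\end{lemma}

\begin{proof}
Suppose that two faces have three colours. In each class, connect its vertices on the two faces by a finite path. Take a disc containing both faces and these paths, and in each class add a path stopped at its first exit from the disc. The two faces and the exterior of the disc are then each joined to three disjoint connected sets. This is a planar $K_{3,3}$ minor, which is impossible.

For the second claim, give an oriented edge from colour $j$ to colour $l$ the value $1$, $-1$ or $0$ according as $l-j\equiv1$, $-1$ or $0$ modulo $3$. By assumption some closed walk visits the three classes in turn, and its values sum to $3$. Around a face with at most two colours the sum is $0$. Since every closed walk is an integer combination of face boundaries, some face has three colours.
\end{proof}

\section{Semi-infinite geodesics and Busemann functions}\label{geo}

\subsection{Calibrated functions}
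Call $h:\calD_v\to\bR$ \emph{calibrated} if
\[
h(v)=\min_{w\sim v}\{\tau_{vw}+h(w)\}\qquad\text{for every }v .
\]
Then $|h(v)-h(w)|\leq T(v,w)$. The \emph{$h$-defect} of a path $(v_0,v_1,\dots)$ is the sum of the non-negative terms $\tau_{v_nv_{n+1}}+h(v_{n+1})-h(v_n)$. From every vertex there is an infinite path of defect zero. Such a path is a ray, and we call it an \emph{$h$-ray}. We say that $h$ \emph{has direction $\theta$} if from every vertex there is an $h$-ray with direction $\theta$. If $h'$ is also calibrated and $w$ lies on a path from $v$ of $h$-defect at most $\eps$, then
\begin{equation}\label{emono}
h(w)\leq h(v)+\eps\qquad\text{and}\qquad(h-h')(w)\leq(h-h')(v)+\eps .
\end{equation}

The elements of $\calH_\theta$ are calibrated, because $T(\cdot,z)$ satisfies the equation away from $v(z)$. For a ray $g=(z_n)$, the quantity $T(v,z_n)-T(z_0,z_n)$ is non-increasing in $n$ and bounded below. So $h_g$ exists and is calibrated, and $g$ is an $h_g$-ray. By following $\rho(v,z_n)$ and then $g$ we see that
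\begin{equation}\label{eappr}
\text{from every vertex, paths of arbitrarily small $h_g$-defect coalesce with $g$.}
\end{equation}
The next lemma is the usual path-crossing inequality.

\begin{lemma}\label{lfour}
Let $h_1,\dots,h_4$ be calibrated functions with four distinct directions in cyclic order, or the Busemann functions of four pairwise non-coalescing rays in cyclic order. For vertices $x,y$ put $\Delta h:=h(x)-h(y)$. Then
\[
\min\{\Delta h_2,\Delta h_4\}\leq\max\{\Delta h_1,\Delta h_3\}.
\]
\end{lemma}

\begin{proof}
For each $j$ take a path of $h_j$-defect at most $\eps$ with the given direction, or coalescing with the given ray. Start it at $x$ for odd $j$ and at $y$ for even $j$. By (P1), an odd path $j$ and an even path $l$ share a vertex $z$. By \eqref{emono},
\[
(h_j-h_l)(y)-\eps\leq(h_j-h_l)(z)\leq(h_j-h_l)(x)+\eps ,
\]
so $\Delta h_l\leq\Delta h_j+2\eps$. Let $\eps\to0$.
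\end{proof}

\subsection{Directions and linear growth}
The following construction is that of Damron and Hanson \cite{DH14}, carried out on the vertices $\hat a$.

\begin{lemma}\label{ldh}
For each $\theta$ there is almost surely a calibrated function $h$ with direction $\theta$ such that $h(w)=-\mu\la w,e^{i\theta}\ra+o(|w|)$ for regular $w$.
\end{lemma}

\begin{proof}
For $r\in\bR$ and $a\in L\bZ^2$ put
\[
h_r(v):=\min\{T(v,\hat b):b\in L\bZ^2,\ \la b,e^{i\theta}\ra\geq r\},\qquad\varphi_r(a):=h_r(\hat a)-h_r(\hat0).
\]
Let $\calK(\omega)\subseteq\bR^{L\bZ^2}$ be the compact set of arrays $(h(\hat a)-h(\hat0))_a$ with $h$ calibrated. Every subsequential limit of $h_r-h_r(\hat0)$ as $r\to\infty$ is calibrated. Hence the distance from $\varphi_r$ to $\calK(\omega)$, in a product metric, tends to zero almost surely.

Let $Q_n$ be the law of $(\omega,\varphi_r)$ with $r$ independent and uniform on $[0,n]$. These laws are tight because $|\varphi_r(a)|\leq T(\hat0,\hat a)$. Let $Q$ be a subsequential limit. As the first marginal is fixed, the convergence holds for all bounded test functions that are measurable in $\omega$ and continuous in $\varphi$. So $\varphi\in\calK(\omega)$ holds $Q$-almost surely. A translation changes $r$ by a constant, so $\varphi$ has stationary increments under $Q$.

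Put $\kappa(r):=\bE h_r(\hat0)$. By Lemma \ref{lreg} and the $L^3$ bound $\|T(\hat0,\hat b)\|_3\leq C|b|$, we have $\kappa(r)/r\to\mu$. Thus
\[
\bE_Q\varphi(a)=\lim_{n\to\infty}\frac1n\int_0^n\big[\kappa(r-\la a,e^{i\theta}\ra)-\kappa(r)\big]dr=-\mu\la a,e^{i\theta}\ra .
\]
By (E2), $\varphi(a)=-\la a,p\ra+o(|a|)$ for a random vector $p$ with mean $\mu e^{i\theta}$. Lemma \ref{lreg}(iii) gives $|p|\leq\mu$, and so $p=\mu e^{i\theta}$ almost surely. With Lemma \ref{lreg}(i), this yields a calibrated $h$ with the stated growth.

For regular $w$ on an $h$-ray from $v$ we have $T(v,w)=h(v)-h(w)$, that is, $\mu|w|=\mu\la w,e^{i\theta}\ra+o(|w|)$. So the regular vertices of the ray have direction $\theta$. By Lemma \ref{lreg}(ii), so does the whole ray.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
(a) Apply Lemma \ref{ldh} to all rational multiples of $\pi$. Let $\alpha\neq\beta$ be two of them, and let $g_\alpha,g_\beta$ be rays from $v$ with these directions. Beyond their common initial segment they form a bi-infinite path $\Lambda$. By uniqueness of geodesics, a geodesic from $v$ that leaves $g_\alpha\cup g_\beta$ never returns to it. By (P2), the limit directions of any ray from $v$ lie in one of the two closed arcs with endpoints $\alpha,\beta$. As $\alpha,\beta$ range over a dense set, the ray has a direction.

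Now let $(z_n)$ have direction $\theta\in(\alpha,\beta)$. For large $n$, $\rho(v,z_n)$ lies in the union of $g_\alpha\cup g_\beta$ and the component of $\bR^2\setminus\Lambda$ corresponding to $(\alpha,\beta)$. So every limit ray has its direction in $[\alpha,\beta]$, and we let $\alpha,\beta\to\theta$. If $h\in\calH_\theta$ is the limit along $(z_n)$, these limit rays are $h$-rays. Hence every $h\in\calH_\theta$ has direction $\theta$.

(b) First let $w$ be regular and put $\Delta h:=h(0)-h(w)$. Fix a large $N$, and let $h_l$ be given by Lemma \ref{ldh} for $\theta_l:=2\pi l/N$. In this paragraph an \emph{error} is a term $O(|w|/N)+o(|w|)$, uniform in $\theta$ and $h\in\calH_\theta$. Choose $l$ with $\theta\in(\theta_{l-1},\theta_{l+1})$, and let $m:=\max\{\Delta h_{l-1},\Delta h_{l+1}\}$. Up to an error, $m=\mu\la w,e^{i\theta}\ra$. If $\Delta h>m$, then Lemma \ref{lfour} gives $\Delta h_j\leq m$ for all $j\neq l$. In that case $m\geq\mu|w|$ up to an error, while $\Delta h\leq T(0,w)=\mu|w|+o(|w|)$. So in all cases $\Delta h\leq m$ up to an error. Exchanging $0$ and $w$ gives the matching lower bound. Since $N$ is arbitrary,
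\[
h(w)=-\mu\la w,e^{i\theta}\ra+o(|w|)\qquad\text{uniformly, for regular }w .
\]

For an arbitrary far vertex $v$, Lemma \ref{lreg}(ii) gives regular vertices $w$ on an $h$-ray from $v$ and $w'$ on $\rho(0,v)$, both within $o(|v|)$ of $v$. Then
\begin{align*}
h(v)&=T(v,w)+h(w)\geq T(0,v)-T(0,w)+h(w),\\
h(v)&\leq T(v,w')+h(w')=T(0,v)-T(0,w')+h(w'),
\end{align*}
and (b) follows.

(c) Take the union of the sets $\Theta$ over all pairs of seeds and all starting times $(0,q)$ with $q$ rational. By Lemma \ref{larcs} it is countable, and its law is rotation invariant. By Fubini's theorem it almost surely misses a fixed $\theta$. Then, for all $v,w$ and rational $q$, the inequality $T(v,z)-T(w,z)\leq q$ either holds for all far $z$ with argument near $\theta$ or fails for all of them. So $T(v,z)-T(w,z)$ converges as $z$ goes to infinity in direction $\theta$.
\end{proof}

We record two consequences of (b) and Lemma \ref{lreg}(iii). They hold at \emph{all} vertices, uniformly in $\theta,\theta'$ and in $h\in\calH_\theta$, $h'\in\calH_{\theta'}$:
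\begin{align}
h(v)&\geq-\mu\la v,e^{i\theta}\ra-o(|v|),\label{elow}\\
(h-h')(v)&=\mu\la v,e^{i\theta'}-e^{i\theta}\ra+o(|v|).\label{ediff}
\end{align}

\subsection{The area estimate}
Let $h_1,h_2,h_3$ be Busemann functions of rays. Given $s\in\bR^3$, the \emph{colour} of a vertex $v$ is the index that minimizes $h_j(v)+s_j$. Only differences of the coordinates of $s$ matter. By the measure of a set of $s$, or of starting times $t$, we mean planar Lebesgue measure in the coordinates $(s_2-s_1,s_3-s_1)$. It does not depend on the labelling. For almost every $s$ there are no ties. By \eqref{emono} and \eqref{eappr}, each non-empty colour class is then connected and contains a tail of the corresponding ray, so Lemma \ref{lcol} applies.

Let $a_f(h_1,h_2,h_3)$ be the measure of the set of $s$ for which the face $f$ has three colours. Now put seeds $x_1,x_2,x_3$ at the vertices of $f$. We say that $x_j$ \emph{owns} $h$ if $t_j+h(x_j)<t_l+h(x_l)$ for both $l\neq j$. If $x_j$ owns $h_g$, then a tail of $g$ lies in $\calB_j$. The following is an elementary case of the row--column duality of tropical convexity \cite{DS04}.

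\begin{lemma}\label{ldual}
The set of $t$ for which $h_1,h_2,h_3$ have three different owners has measure $a_f(h_1,h_2,h_3)$.
\end{lemma}

\begin{proof}
Each $x_j$ has colour $j$ exactly when $h_j(x_j)+s_j<h_l(x_j)+s_l$ for all $j\neq l$. The measure-preserving substitution $s_j=-t_j-h_j(x_j)$ turns this into the statement that each $x_l$ owns $h_l$. Sum over the six labellings of the vertices.
\end{proof}

For an open arc $I$, let $A_f(I)$ be the measure of the set of $t$ for which $\Theta_1$, $\Theta_2$ and $\Theta_3$ all meet $I$. For a non-negative, translation covariant function $X_f$ of the faces we write
\[
\overline X:=\bE\sum_{f:\,c(f)\in[0,1)^2}X_f=\lim_{R\to\infty}\frac1{\pi R^2}\sum_{f\subseteq D(R)}X_f .
\]
The limit holds almost surely by the ergodic theorem, whether or not $\overline X$ is finite.

\begin{proposition}\label{pcap}
There is a constant $C$ such that $\overline{A(I)}\leq C|I|^2$ whenever $|I|\leq1$.
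\end{proposition}

\begin{proof}
Let $\theta$ be the midpoint of $I$, and let $g_\pm$ be rays with directions $\theta\pm\pi/2$ and Busemann functions $h_\pm$.

\emph{Step 1: reduction to finitely many rays.} If $\Theta_j$ meets $I$, then by Lemma \ref{larcs} there is a ray with direction in $I$ whose Busemann function is owned by $x_j$ as soon as $t_j$ is decreased. So on each line parallel to the $t_j$-axis there is at most one point at which $\Theta_j$ meets $I$ while $x_j$ owns no such function. Hence $A_f(I)$ is the measure of the set of $t$ for which each seed owns the Busemann function of a ray with direction in $I$. This set is a union of open sets indexed by triples of rays, and countably many of them suffice.

It is therefore enough to consider a finite family of pairwise non-coalescing rays $g_0,\dots,g_N$ with directions in $I$, and to obtain a bound that is uniform in the family. Label them so that $g_-,g_0,\dots,g_N,g_+$ are in cyclic order, and put $h_l:=h_{g_l}$.

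Suppose that each $h_l$ has an owner, which is so for almost every $t$, and that all three seeds occur as owners. Say that $x_1$ owns $h_0$. The set $\calB_2\cup\calB_3$ is connected, because $x_2$ and $x_3$ are adjacent. By (P1), no index owned by $x_1$ lies between an index owned by $x_2$ and one owned by $x_3$. So $h_0,h_l,h_{l+1}$ have three different owners for some $l$. By Lemma \ref{ldual}, it remains to show that, uniformly in the family,
\begin{equation}\label{efan}
\sum_{f\subseteq D(R)}\ \sum_{l=1}^{N-1}a_f(h_0,h_l,h_{l+1})\leq\big(12\mu|I|+o(1)\big)^2R^2 .
\end{equation}

\emph{Step 2: oscillations.} Let $n:=e^{i(\theta+\pi/2)}$ and $p_\pm:=v(\pm6Rn)$. Let $v\in D(R)$ and $\Delta h:=h(v)-h(p_+)$. We have $\la6Rn-v,n\ra\geq5R$, whereas $|\la6Rn-v,e^{i\alpha}\ra|\leq4R$ for $\alpha\in I$. By \eqref{ediff}, once $R$ exceeds a threshold that depends neither on $v$ nor on the family,
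\[
\Delta h_-<\Delta h_l<\Delta h_+\qquad\text{for all }l .
\]
Lemma \ref{lfour} for $g_-,g_l,g_{l+1},g_+$ now forces $\Delta h_l\leq\Delta h_{l+1}$. The same argument with $p_-$ gives the opposite inequality. Thus $u_l:=h_{l+1}-h_l$ satisfies
\[
u_l(p_+)\leq u_l(v)\leq u_l(p_-)\qquad\text{for all }v\in D(R).
\]
Put $\delta_l:=u_l(p_-)-u_l(p_+)$ and $\delta:=\sum_{l=0}^{N-1}\delta_l$. The sum telescopes, and \eqref{ediff} gives
\[
\delta=(h_N-h_0)(p_-)-(h_N-h_0)(p_+)\leq12\mu|I|R+o(R).
\]
On $D(R)$ the oscillation of $u_l$ is at most $\delta_l$, and that of $h_l-h_0$ is at most $\delta$.

\emph{Step 3: counting.} Suppose that a face in $D(R)$ has three colours for $(h_0,h_l,h_{l+1})$ and the constants $(s_0,s_l,s_{l+1})$. Then $s_l-s_{l+1}$ lies between two values of $u_l$ on that face, and $s_0-s_l$ lies between two values of $h_l-h_0$. These constants form a set of measure at most $\delta_l\delta$. By Lemma \ref{lcol}, almost every choice of constants is counted by at most one face. Hence $\sum_{f\subseteq D(R)}a_f(h_0,h_l,h_{l+1})\leq\delta_l\delta$. Summing over $l$ gives \eqref{efan}.
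\end{proof}

\begin{proposition}\label{pzero}
Almost surely, for any three rays with the same direction and for almost every $s$, no face has three colours.
\end{proposition}

\begin{proof}
Let $Z_f$ be the measure of the set of $t$ for which $\Theta_1\cap\Theta_2\cap\Theta_3\neq\emptyset$. Cover the circle by $N$ open arcs of length $4\pi/N$. Proposition \ref{pcap} gives $\overline Z\leq CN(4\pi/N)^2$ for all large $N$. So almost surely $Z_f=0$ for all faces. By Lemma \ref{ldual}, $a_f(h_1,h_2,h_3)\leq Z_f$ whenever the three rays have the same direction.
\end{proof}

\subsection{At most two Busemann functions}
Proposition \ref{pzero} leaves the possibility that the middle colour class is a bi-infinite strip separating the other two. We close such a strip by raising finitely many passage times.

\begin{proposition}\label{pmid}
Almost surely the following holds. If $g_-,g_0,g_+$ are pairwise non-coalescing rays with the same direction and $g_0$ lies between the other two, then $h_{g_0}=h_{g_-}$ or $h_{g_0}=h_{g_+}$.
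\end{proposition}

\begin{proof}
Let $\Omega'$ be an event of probability one on which geodesics are unique and Lemma \ref{lreg} (for $T$ and for the graph distance), Theorem \ref{t4}(a),(b) and Proposition \ref{pzero} hold. Fix $\omega\in\Omega'$ satisfying Lemma \ref{lmod}. Let $\theta$ be the common direction, write $h_j:=h_{g_j}$, and suppose that $h_0\neq h_\pm$.

\emph{Step 1: the constants.} The functions $h_0-h_\pm$ vanish at the origin, so they are not constant. By \eqref{emono} and \eqref{eappr}, $h_0-h_\pm$ decreases to its infimum along $g_0$ and increases to its supremum along $g_\pm$. Hence there are $\eta>0$, a bounded open rectangle $S$, and disjoint tails $\gamma_j$ of the rays $g_j$, such that for all $(s_-,s_+)\in S$
\begin{equation}\label{estrict}
h_\pm+s_\pm<h_0\ \text{ on }\gamma_\pm,\qquad h_0+\eta<h_\pm+s_\pm\ \text{ on }\gamma_0 .
\end{equation}
We take $s_0=0$. After shortening the tails, join $\gamma_-$ to $\gamma_+$ by a finite path $P$ so that $\Lambda:=\gamma_-\cup P\cup\gamma_+$ is self-avoiding. Let $W$ be the component of $\bR^2\setminus\Lambda$ that contains a tail of $g_0$.

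\emph{Step 2: the modification.} Let $R$ be large, and consider the edges with an endpoint in $W\cap D(R)$. Replace those of their passage times that are at most $\lambda$ by values greater than $\lambda$. By \eqref{elambda} and Lemma \ref{lmod}, we can do this so that the new configuration lies in $\Omega'$. Primes will refer to it. No edge of $\Lambda$ is changed, and we shorten $\gamma_0$ so that it avoids $D(R)$.

Since $T'\geq T$, the three tails are still rays. With $z_n$ running along $\gamma_j$, put
\[
h_j'(v):=\lim_{n\to\infty}\big[T'(v,z_n)+h_j(z_n)\big].
\]
Up to an additive constant this is the new Busemann function of $\gamma_j$. We have $h_j'\geq h_j$, with equality on $\gamma_j$, so \eqref{estrict} holds for the functions $h_j'$ too. From now on colours are defined by these functions, for an $s\in S$ that produces no ties.

\emph{Step 3: for large $R$, no vertex of $\Lambda$ has colour $0$.} On $\gamma_\pm$ this follows from \eqref{estrict}. Walking along $\Lambda$ shows that $h_-'+s_-\leq K$ on $P$, where $K$ depends neither on $R$ nor on $s$. Suppose that a vertex of $P$ has colour $0$. By \eqref{emono} and \eqref{eappr}, a path of $h_0'$-defect less than one, all of whose vertices have colour $0$, leads from it into $\gamma_0$. This path avoids $\gamma_\pm$. After its last vertex $v$ on $P$ it therefore stays in $W$. Let $w$ be its first vertex after $v$ outside $D(R)$. All its edges between $v$ and $w$ have passage times greater than $\lambda$. By \eqref{elow},
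\[
h_0'(v)\geq\lambda\operatorname{dist}(v,w)+h_0(w)-1\geq(\lambda\nu-\mu)|w|-o(|w|).
\]
The error term comes from the original configuration and $|w|>R$. So we can choose $R$, independently of the new passage times and of $s$, such that $h_0'(v)>K$. Then $v$ does not have colour $0$, a contradiction.

\emph{Step 4: every two colour classes are adjacent.} Let $\Lambda_*$ consist of $\gamma_0$, a ray with direction $\theta+\pi$, and a finite path joining them. By \eqref{elow}, $h_+'$ is bounded below on $\Lambda_*\setminus\gamma_0$. Along $\gamma_-$, by \eqref{ediff} and Lemma \ref{lreg}(iii),
\[
h_+'(y)=h_-'(y)+o(|y|)\leq-\mu|y|+o(|y|)\longrightarrow-\infty .
\]
Take $y$ far along $\gamma_-$, and a path from $y$ of $h_+'$-defect less than $\eta$ that coalesces with $\gamma_+$. By (P1) it meets $\Lambda_*$ at some vertex $z$. The first inequality in \eqref{emono} forces $z\in\gamma_0$. The second, with \eqref{estrict}, gives
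\[
(h_+'+s_+-h_0')(y)\geq(h_+'+s_+-h_0')(z)-\eta>0 .
\]
Thus $h_-'+s_-<h_0'<h_+'+s_+$ at $y$, and $y$ has colour $-$. Along a path of small $h_0'$-defect from $y$ into $\gamma_0$ the inequality $h_0'<h_+'+s_+$ persists. This path has no vertex of colour $+$ and ends in colour $0$, so the classes $-$ and $0$ are adjacent. By symmetry, $\gamma_+$ has a vertex of colour $+$, and the classes $+$ and $0$ are adjacent. Finally, $\Lambda$ has vertices of colours $-$ and $+$ and none of colour $0$, so these two classes are adjacent as well.

By Lemma \ref{lcol}, some face has three colours for almost every $s\in S$. This contradicts Proposition \ref{pzero} in the new configuration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
(a) Rays with distinct Busemann functions do not coalesce, and among three such rays with the same direction one lies between the others. So the first claim follows from Proposition \ref{pmid}. Let $h\in\calH_\theta$. For each $v$ take an $h$-ray $g=(z_n)$ from $v$ with direction $\theta$. Then
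\[
h(w)\leq T(w,z_n)+h(z_n)=T(w,z_n)-T(v,z_n)+h(v)\longrightarrow h_g(w)-h_g(v)+h(v),
\]
with equality at $w=v$. So $h$ is an infimum of functions of the form $H^{\theta\pm}+c$, which proves the second claim.

(b) For an oriented edge $e=(u,u')$, let $T^e$ and $d^e$ be the passage and arrival times with $e$ deleted, and put
\[
\kappa(v):=d^e(v)-d^e(u)-T^e(u',v).
\]
This function does not depend on $\tau_e$. As $\bF$ is continuous, almost surely $\tau_e\neq\limsup_{|v|\to\infty}\kappa(v)$ for all seeds and all $e$.

Suppose that $e$ is an edge of the forest, oriented away from its seed, and that the set $\calS$ of descendants of $u'$, including $u'$, is infinite. On $\calS$ we have $\kappa-\tau_e=d^e-d\geq0$. Conversely, every $v$ with $\kappa(v)>\tau_e$ has $d(v)<d^e(v)$ and so lies in $\calS$. Hence, for some $\eta>0$, infinitely many $v\in\calS$ satisfy $d^e(v)\geq d(v)+\eta$. This inequality passes from $v$ to its ancestors in $\calS$. By K\"onig's lemma, some ray $g_0$ of the forest passes through $e$ and satisfies
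\begin{equation}\label{erobust}
d^e(z)\geq d(z)+\eta\qquad\text{for all }z\in g_0\cap\calS .
\end{equation}

Now suppose that three rays of the forest have direction $\theta$, with $g$ between $g_-$ and $g_+$. Join tails of $g_-$ and $g_+$ by a finite path $P$ into a bi-infinite self-avoiding path. Let $W$ be the component of its complement that contains a tail of $g$. Choose $e$ so far along $g$ that $u'\in W$, that $e$ is not on $g_\pm$, and that $d(u')>\max_Pd$. Then $\calS\subseteq W$. By (P2), the ray $g_0$ found above has direction $\theta$ and lies between $g_-$ and $g_+$.

For $j\in\{-,0,+\}$ put $b_j(v):=\lim\,[T(v,z)-d(z)]$, as $z\to\infty$ along $g_j$. This is $h_{g_j}$ up to a constant, and $b_j\geq-d$ with equality on $g_j$. In particular $b_0\leq b_\pm$ on $g_0$. On the other hand, let $v\in g_\pm$ satisfy $d(v)\geq d(u')+\eta$, and let $z\in g_0\cap\calS$. Then
\[
d(v)+T(v,z)\geq d(z)+\eta .
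\]
Indeed, if $\rho(v,z)$ avoids $e$, this follows from \eqref{erobust}. Otherwise $T(v,z)\geq T(u',z)=d(z)-d(u')$. Therefore $b_0\geq b_\pm+\eta$ far along $g_\pm$. Neither $b_0-b_-$ nor $b_0-b_+$ is constant, which contradicts Proposition \ref{pmid}.
\end{proof}

\subsection{Competition and area}

\begin{lemma}\label{ltri}
Let $\alpha,\beta,\gamma$ be distinct directions, and let $\Delta$ be the area of the triangle with vertices $e^{i\alpha},e^{i\beta},e^{i\gamma}$. Then $\overline{a(H^\alpha,H^\beta,H^\gamma)}=2\mu^2\Delta$.
\end{lemma}

\begin{proof}
Fix an $s$ without ties. On a large circle, consider the arc from $\alpha$ to $\beta$ that avoids $\gamma$. At each of its points one of $\alpha,\beta$ is strictly closer than $\gamma$. By \eqref{ediff}, the tiles along this arc go from the colour of $H^\alpha$ to that of $H^\beta$ without using the third colour. So every two classes are adjacent, and by Lemma \ref{lcol} exactly one face $f(s)$ has three colours.

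The number $s_2-s_1$ lies between two values of $H^\alpha-H^\beta$ on $f(s)$, and similarly for $s_3-s_1$. By \eqref{ediff} and Lemma \ref{lreg}(ii), with $x=c(f(s))$,
\[
(s_2-s_1,s_3-s_1)=\Phi(x)+o(|x|),\qquad\Phi(x):=\mu\big(\la x,e^{i\beta}-e^{i\alpha}\ra,\la x,e^{i\gamma}-e^{i\alpha}\ra\big).
\]
The linear map $\Phi$ has $|\det\Phi|=2\mu^2\Delta>0$. For each $\eps>0$ and large $R$, the set $\{s:f(s)\subseteq D(R)\}$ therefore lies between $\Phi(D((1-\eps)R))$ and $\Phi(D((1+\eps)R))$, up to null sets. Its measure is $\sum_{f\subseteq D(R)}a_f$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Fubini's theorem, almost surely the conclusions of Theorem \ref{t1} hold for every face and almost every $t$. Suppose that all three species survive. The union of any two territories is connected, so by (P1) each $\Theta_j$ is a single arc. Thus $\Theta$ has three points, and an open arc $I$ meets all three $\Theta_j$ exactly when it contains at least two of these points. The $\bM$-measure of this event is $\frac12\overline{A(I)}$.

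Let $I=(\alpha,\beta)$ have length $\phi$ and midpoint $\gamma$, and put $I':=(\alpha,\gamma)$ and $I'':=(\gamma,\beta)$. For almost every $t$ each of $H^\alpha,H^\gamma,H^\beta$ has an owner. Then the corresponding direction belongs to the arc of that owner only. The arc $I$ contains at least two points of $\Theta$ if and only if one of three mutually exclusive cases occurs:
\begin{itemize}
\item $I'$ contains at least two points of $\Theta$;
\item $I''$ contains at least two points of $\Theta$;
\item each of $I'$, $I''$ and the complement of $I$ contains one point of $\Theta$.
\end{itemize}
The last case means that $H^\alpha,H^\gamma,H^\beta$ have three different owners, and it cannot occur if $\phi=2\pi$. By Lemmas \ref{ldual} and \ref{ltri},
\[
\overline{A(I)}=\overline{A(I')}+\overline{A(I'')}+2\mu^2\operatorname{area}(e^{i\alpha},e^{i\gamma},e^{i\beta}).
\]
Iterate this identity. After $n$ steps the remaining $2^n$ arcs contribute at most $C\phi^22^{-n}$, by Proposition \ref{pcap}. The triangles exhaust the segment of the unit disc bounded by $I$ and its chord, whose area is $(\phi-\sin\phi)/2$. Hence
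\[
\overline{A(I)}=\mu^2(\phi-\sin\phi).
\]
The case $\phi=2\pi$ gives the total mass of $\bM$, and \eqref{elaw} follows.

Let $\ell:=\min_j|\Theta_j|$ and $\phi\leq2$. The arc $(\alpha,\alpha+\phi)$ contains two points of $\Theta$ exactly when it contains some $\Theta_j$. The set of such $\alpha$ has length between $(\phi-\ell)_+$ and $3(\phi-\ell)_+$. Integrating \eqref{elaw} over $\alpha$ gives
\[
\bE_\bQ(\phi-\ell)_+\leq\phi-\sin\phi\leq3\,\bE_\bQ(\phi-\ell)_+ .
\]
With $\phi=2\eps$, the first inequality gives $\eps\,\bQ(\ell\leq\eps)\leq(2\eps)^3/6$. With $\phi=\eps$, the second gives $3\eps\,\bQ(\ell\leq\eps)\geq\eps-\sin\eps\geq19\eps^3/120$. This proves \eqref{esmall}.
\end{proof}

\subsection{The square lattice}

\begin{proof}[Proof of Theorem \ref{t6}]
The proofs of Theorems \ref{t1} and \ref{t5} did not use Theorem \ref{t4}(c). We list the changes needed in the other steps.

Let $m$ be the time constant norm. By the shape theorem \cite{CD81}, Lemma \ref{lreg} holds with all vertices regular, $\hat a=a$, and $m(x)$ in place of $\mu|x|$. Add one diagonal to each unit square. The diagonals are not available to geodesics, but they define faces and adjacency in Lemma \ref{lcol} and Proposition \ref{pcap}.

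Replace $\mu e^{i\theta}$ by $p_\theta:=\nabla m(e^{i\theta})$. By the assumptions on the shape, $\theta\mapsto p_\theta$ is a homeomorphism onto the boundary of the dual unit ball, and each $p_\theta$ is an extreme point of that ball. Also $\la x,p_\theta\ra\leq m(x)$, with equality for $x\neq0$ only in direction $\theta$. Use the targets $\{b:\la b,p_\theta\ra\geq r\}$ in Lemma \ref{ldh}, so that $\kappa(r)/r\to1$. That lemma and Theorem \ref{t4}(a),(b) then follow as before, with the modulus of continuity of $\theta\mapsto p_\theta$ at $1/N$ in place of $1/N$.

In Proposition \ref{pcap} take a unit vector $n$ with $\la n,p_\theta\ra=0$, rays $g_\pm$ in the directions of $\pm n$, and vertices $p_\pm$ nearest to $\pm KRn$. For $v\in D(R)$ and $\alpha\in I$,
\[
\la KRn-v,\nabla m(n)\ra\geq KR\,m(n)-CR,\qquad|\la KRn-v,p_\alpha\ra|\leq KR|p_\alpha-p_\theta|+CR .
\]
So Step 2 goes through for a large constant $K$ and all sufficiently short arcs $I$. It gives $\overline{A(I)}\leq C(\operatorname{diam}\{p_\alpha:\alpha\in I\})^2$. The boundary of the dual ball has finite length, so the sum of these bounds over the covers used in Proposition \ref{pzero} tends to zero.

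Finally, take $\lambda$ strictly between $\bE\tau_e$ and the top of the support of $\bF$. Since $m(w)\leq\|w\|_1\bE\tau_e$, the lower bound in Step 3 of Proposition \ref{pmid} becomes $(\lambda-\bE\tau_e)\|w\|_1-o(|w|)$. The remaining arguments are unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A20} D. Ahlberg, Existence and coexistence in first-passage percolation, arXiv:2001.04142.

\bibitem{AH} D. Ahlberg and C. Hoffman, Random coalescing geodesics in first-passage percolation, arXiv:1609.02447.

\bibitem{B10} M. Bj\"orklund, The asymptotic shape theorem for generalized first passage percolation, \emph{Ann. Probab.} 38 (2010), 632--660.

\bibitem{BD91} D. Boivin and Y. Derriennic, The ergodic theorem for additive cocycles of $\bZ^d$ or $\bR^d$, \emph{Ergodic Theory Dynam. Systems} 11 (1991), 19--39.

\bibitem{B25} O. Busani, Non-existence of three non-coalescing infinite geodesics with the same direction in the directed landscape, \emph{Probab. Theory Related Fields} (2025).

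\bibitem{C11} D. Coupier, Multiple geodesics with the same direction, \emph{Electron. Commun. Probab.} 16 (2011), 517--527.

\bibitem{CD81} J. T. Cox and R. Durrett, Some limit theorems for percolation processes with necessary and sufficient conditions, \emph{Ann. Probab.} 9 (1981), 583--603.

\bibitem{DH14} M. Damron and J. Hanson, Busemann functions and infinite geodesics in two-dimensional first-passage percolation, \emph{Comm. Math. Phys.} 325 (2014), 917--963.

\bibitem{DS04} M. Develin and B. Sturmfels, Tropical convexity, \emph{Doc. Math.} 9 (2004), 1--27.

\bibitem{GM05} O. Garet and R. Marchand, Coexistence in two-type first-passage percolation models, \emph{Ann. Appl. Probab.} 15 (2005), 298--330.

\bibitem{G99} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem{HP98} O. H\"aggstr\"om and R. Pemantle, First passage percolation and a model for competing spatial growth, \emph{J. Appl. Probab.} 35 (1998), 683--692.

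\bibitem{HW65} J. M. Hammersley and D. J. A. Welsh, First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory, in \emph{Bernoulli, Bayes, Laplace Anniversary Volume}, Springer, 1965, 61--110.

\bibitem{H05} C. Hoffman, Coexistence for Richardson type competing spatial growth models, \emph{Ann. Appl. Probab.} 15 (2005), 739--747.

\bibitem{HN01} C. D. Howard and C. M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation, \emph{Ann. Probab.} 29 (2001), 577--623.

\bibitem{I09} S. Ivanov, Filling minimality of Finslerian 2-discs, arXiv:0910.2257.

\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, Geodesics with a common direction in the planar corner growth model, arXiv:2612.13572.

\bibitem{LN96} C. Licea and C. M. Newman, Geodesics in two-dimensional first-passage percolation, \emph{Ann. Probab.} 24 (1996), 399--410.

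\bibitem{O26} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{P07} L. P. R. Pimentel, Multi-type shape theorems for FPP models, arXiv:math/0411583.

\bibitem{VW90} M. Q. Vahidi-Asl and J. C. Wierman, First-passage percolation on the Voronoi tessellation and Delaunay triangulation, in \emph{Random Graphs '87}, Wiley, 1990, 341--359.

\end{thebibliography}

\end{document}
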